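# Periodic minimizers in 2D and 3D local mean field theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the ground states of a rotation invariant Ginzburg–Landau functional with a piecewise parabolic double well and a reflection positive repulsion, in dimensions two and three. For three classes of interactions, and for *every* coupling strength, the ground states are exactly one-dimensional periodic stripes or constants. The classes contain the Coulomb and Yukawa interactions, the $1/|x|$ interaction in the plane, and summable interactions with any power law tail. The interfaces are diffuse, and they need not be thin compared with the period.

## 1. Introduction

A short range attraction competing with a long range repulsion produces stripes in magnetic films [SA], diblock copolymers [OK] and, it is believed, two-dimensional electron gases [SK]. The standard description is a local mean field free energy with three terms: a squared gradient, a double well and a repulsive pair interaction. Giuliani, Lebowitz and Lieb [GLL] minimized such functionals on the line. For a reflection positive interaction and an even well that is convex on the positive axis, they showed that the minimum is reached by a periodic profile or a constant.

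In two or three dimensions one must also explain why a rotation invariant energy selects a direction. This has recently been done for sharp interface models, in which a perimeter replaces the gradient and the well [DR2, R1, R2]. For diffuse interfaces, the results known to us require an anisotropic energy, thin interfaces and a nearly critical coupling [DKR].

Here we treat the isotropic diffuse problem with no small parameter. The well is $(|\phi|-1)^2$, the one in the worked example of [GLL]. Its special form is essential to the proof, and the quartic well is not covered. Section 2 states the results and Section 3 proves them. In Section 4 we locate the transition from the uniform to the striped state in the example of [GLL]. Section 5 compares the method with earlier work.

## 2. The model and the main results

Let $d\le3$. The formal functional is

$$\mathcal E(\phi)=\int_{\mathbb R^d}\Big[|\nabla\phi|^2+(|\phi|-1)^2\Big]dx+\iint\phi(x)v(x-y)\phi(y)\,dx\,dy, \tag{2.1}$$

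where

$$\hat v(k)=K(|k|^2),\qquad K(p)=\lambda\int_{[0,\infty)}\frac{\nu(dz)}{p+z}.$$

Here $\lambda>0$, and $\nu\neq0$ is a positive measure with $\int(1+z)^{-1}\nu(dz)<\infty$. Thus $v$ is a superposition of Yukawa potentials. For $d=1$ these include the interactions of [GLL]. We single out three classes, none of which restricts $\lambda$.

**(A)** $\nu$ is supported in $[0,1/6]$. This says that the repulsion has a longer range than the bare interface width, which is $1$. The choice $\nu(dz)=z^\gamma dz$ on $[0,1/6]$, with $\gamma>0$, gives the tail $|x|^{-d-2\gamma}$. The tail is dipolar for $d=2$, $\gamma=1/2$.

**(B)** $\sqrt p\,K(p)$ is nonincreasing. This includes $\hat v(k)=\lambda|k|^{-s}$ for $1\le s\le2$. The case $s=2$ is the Ohta–Kawasaki interaction, and $s=1$, $d=2$ is that of the electron gas.

**(C)** $\nu$ is a point mass, so that $v$ is a Yukawa potential of any range.

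Put $S(p)=p+1+K(p)$, with $1/S(0)=0$ when $K(0)=\infty$.

**Definition 1.** *Let $\mathbb T=\mathbb R^d/\Gamma$, where $\Gamma$ is any lattice, and let $\langle\cdot\rangle$ denote the average over $\mathbb T$. The specific energy of a real function $\phi=\sum_k\hat\phi_ke^{ik\cdot x}\in H^1(\mathbb T)$ is*

$$e(\phi)=\big\langle|\nabla\phi|^2+(|\phi|-1)^2\big\rangle+\sum_kK(|k|^2)|\hat\phi_k|^2 .$$

*If $K(0)=\infty$, we require $\hat\phi_0=0$ and omit the term $k=0$.*

From now on, sums over $n$ run over the positive odd integers.

**Definition 2.** *For $0<h<\infty$ let $p_n=(n\pi/h)^2$ and*

$$\phi_h(t)=\sum_n\frac{4\sin(n\pi t/h)}{\pi n\,S(p_n)},\qquad q(h)=\sum_n\frac{8}{\pi^2n^2S(p_n)} .$$

*Let $\phi_\infty\equiv q(\infty)=1/S(0)$. A width $h\in(0,\infty]$ is **optimal** if it maximizes $q$. We set $e_0=1-\max q$.*

Optimal widths exist, since $q$ is continuous on $(0,\infty]$ and $q(0+)=0$.

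**Theorem 1 (Ground states).** *Let $d\le3$, assume (A), (B) or (C), and let $\lambda>0$. Then on every torus*

$$e(\phi)\ge e_0 .$$

*Equality holds if and only if $\phi(x)=\pm\phi_h(\omega\cdot x+t_0)$ for an optimal width $h$, a unit vector $\omega$ and a real $t_0$. There is at most one finite optimal width.*

We deduce this from a criterion that applies to every $\nu$. It involves one more length.

**Definition 3.** *By Lemma 1 below, the equation $S(-z)=0$ has at most one root with $\operatorname{Im}z>0$. If there is one, write it as $\mu^2$ with $\mu=\mu_1+i\mu_2$ and $\mu_1,\mu_2>0$, and let $\ell$ be the first positive zero of $y\mapsto\operatorname{Im}(\sinh(\mu y)/\mu)$. Otherwise let $\ell=\infty$.*

**Theorem 2 (General interactions).** *Let $d\le3$, and let $\nu$ and $\lambda$ be arbitrary. If $q'(h)=0$ for some finite $h\le\ell$, then $h$ is optimal and all the conclusions of Theorem 1 hold.*

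**Corollary 1 (Infinite volume).** *Under the hypotheses of either theorem:*

*(i) The infimum of $e$ on $\mathbb R^d/L\mathbb Z^d$ tends to $e_0$ as $L\to\infty$.*

*(ii) If $v$ is summable and $h$ is optimal, no compactly supported $H^1$ perturbation lowers the energy (2.1) of $\phi_h(\omega\cdot x+t_0)$.*

**Remark.** The width $\infty$ is not optimal if $K(0)=\infty$. It is not optimal for large $\lambda$ either, as one sees by choosing $K(p_1)<K(0)/2$. The same is true for every $\lambda$ if $K(0)<\infty$ and $\int z^{-3/2}\nu(dz)=\infty$, which includes the dipolar tail. Indeed, $h\,(q(h)-q(\infty))$ is then a Riemann sum for

$$\frac4{\pi S(0)}\int_0^\infty\Big[\lambda\int\frac{\nu(dz)}{z(z+k^2)}-1\Big]\frac{dk}{S(k^2)}=+\infty .$$

In all these cases, the ground states in Theorem 1 break both translation and rotation symmetry.

## 3. Proofs of the main results

We absorb $\lambda$ into $\nu$. For measurable $u:\mathbb T\to\{\pm1\}$ define

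$$Q(u)=\sum_k\frac{|\hat u_k|^2}{S(|k|^2)} .$$

If $u\phi=|\phi|$, completing the square gives

$$e(\phi)=1-Q(u)+\sum_kS(|k|^2)\Big|\hat\phi_k-\frac{\hat u_k}{S(|k|^2)}\Big|^2. \tag{3.1}$$

For any other $u$, the right side is an upper bound on $e(\phi)$. The square wave $\operatorname{sign}\sin(\pi t/h)$ has $Q=q(h)$, so $e(\phi_h)\le1-q(h)$. It therefore suffices to prove $Q(u)\le\max q$, with equality only for square waves of optimal width, or for constants when $\infty$ is optimal.

The difficulty is that $-1/S$ may have complex poles, so the effective interaction between the signs may oscillate. The first lemma shows that a single quadratic factor accounts for this.

**Lemma 1.** *There exist $z_0=\xi+i\tau$ with $\tau\ge0$, a probability measure $\eta$ on $[0,\infty)$ with mean $m=2\xi-1$, and a positive measure $\beta$ on $[0,\infty)$ of mass $m$, with the following properties. If $\Pi(z)=(z-z_0)(z-\bar z_0)$, then $\nu=\Pi\eta$ and*

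$$S(p)=\Pi(-p)\int\frac{\eta(dz)}{p+z},\qquad \frac{\Pi(-p)}{S(p)}=p+m-\int\frac{z\,\beta(dz)}{p+z}. \tag{3.2}$$

*In particular $\xi\ge1/2$, and $z_0$ is the only possible root of $S(-z)=0$ in the upper half-plane.*

*Proof.* The function $g(\zeta)=1+\int(z-\zeta)^{-1}\nu(dz)$ maps the upper half-plane into itself. By the Denjoy–Wolff and Julia–Carathéodory theorems [Sh], any such holomorphic map has one of three properties:

- it has a fixed point $z_0$ in the open half-plane;
- there is a real $z_0$ with $g(z_0+it)\to z_0$ and $\lim\operatorname{Im}g(z_0+it)/t\le1$ as $t\downarrow0$;
- $\operatorname{Im}g(\zeta)\ge\operatorname{Im}\zeta$ everywhere.

The third is impossible, since $\operatorname{Im}g(it)/t\to0$ as $t\to\infty$. In the first two cases,

$$\int\frac{\nu(dz)}{z-z_0}=z_0-1,\qquad\int\frac{\nu(dz)}{\Pi(z)}\le1,$$

with equality in the second relation if $\tau>0$. The first relation rules out a negative real $z_0$.

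Let $\eta$ be $\nu/\Pi$, completed to a probability measure by an atom at $z_0$ if necessary. The first relation says that $\int(z-\bar z_0)\eta(dz)=z_0-1$, so the mean of $\eta$ is $2\xi-1$. Integrating

$$\frac{\Pi(-p)}{p+z}=p-z+2\xi+\frac{\Pi(z)}{p+z} \tag{3.3}$$

against $\eta$ gives the first formula in (3.2).

The reciprocal of the Stieltjes function $\int\eta(dz)/(p+z)$ has the form $bp+\int_{[0,\infty)}p(p+z)^{-1}\beta(dz)$, with $b\ge0$ and $\beta\ge0$ [SSV, Theorems 6.2 and 7.3]. This reciprocal equals $p+m+o(1)$ as $p\to\infty$. Hence $b=1$ and $\beta$ has mass $m$, which gives the second formula. ∎

Let $f$ be holomorphic near the half-plane $\operatorname{Re}z\ge0$, and real and $O(1+z)$ on $[0,\infty)$. Write $f=f_1+\Pi f_2$, with $f_1$ real affine and $f_2$ holomorphic, and define

$$\Lambda(f)=-f_1(1)+\int f_2(z)\,z\,\beta(dz).$$

Because $\beta$ is finite, $\Lambda$ is continuous under locally uniform convergence with a uniform bound $O(1+z)$ on $[0,\infty)$. This justifies the interchanges of $\Lambda$ with sums, integrals and derivatives below. With $G_p(z)=(p+z)^{-1}$ and $p>0$, formulas (3.2) and (3.3) give

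$$\Lambda(G_p)=-1/S(p),\qquad\Lambda(1)=-1. \tag{3.4}$$

Fix a finite $h$ and put

$$s_z(y)=\frac{\sinh(\sqrt z\,y)}{\sqrt z},\qquad c_z=1+\cosh(\sqrt z\,h),\qquad\Lambda_h(f)=\Lambda(f/c_z).$$

The functionals always act on the variable $z$. From the definition,

$$\Lambda_h(\Pi f)\ge0\quad\text{if } f\ge0\text{ on }[0,\infty). \tag{3.5}$$

Finally, for $0\le x\le h$ and $p>0$, set

$$\kappa(x)=\Lambda_h\big(s_z(h-x)\big),\qquad N(p)=\Lambda_h(G_p),\qquad J(z)=\int_0^hx\,s_z(h-x)\,dx=\frac{s_z(h)-h}z .$$

The function $\kappa$ is $C^2$ on $[0,h]$ and smooth on $(0,h]$, and $\kappa(h)=0$.

**Lemma 2.** *We have $\kappa(0)<0$ and $\kappa''(0)<0$. For $k>0$,*

$$-\frac1{S(k^2)}=\int_0^h\kappa(x)\cos kx\,dx+(1+\cos kh)\,N(k^2). \tag{3.6}$$

*Moreover,*

$$q(h)=-\int_0^h\Big(1-\frac{2x}h\Big)\kappa(x)\,dx,\qquad -\frac{h^2}2q'(h)=\Lambda_h(J)=\int_0^hx\kappa(x)\,dx. \tag{3.7}$$

*Proof.* Applying $\Lambda_h$ to the elementary identity

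$$\int_0^hs_z(h-x)\cos kx\,dx=\frac{c_z-(1+\cos kh)}{k^2+z}$$

gives (3.6). Summing (3.6) over $k=n\pi/h$ with weights $8/(\pi n)^2$ gives the formula for $q$. Next, we have

$$T(z):=\frac{s_z(h)}{c_z}=\frac{\tanh(\sqrt z\,h/2)}{\sqrt z}=\frac4h\sum_nG_{p_n}(z),\qquad\frac{J(z)}{c_z}=-2T'(z)=\frac8h\sum_nG_{p_n}(z)^2 .$$

Differentiating the series for $q$ gives

$$q'(h)=\frac{16}{h^3}\sum_n\frac{S'(p_n)}{S(p_n)^2}. \tag{3.8}$$

Since $\Lambda(G_p^2)=-S'(p)/S(p)^2$, this proves the rest of (3.7). Finally, by (3.4) and $S(p)>p$,

$$\kappa(0)=\Lambda(T)=-\frac4h\sum_n\frac1{S(p_n)}<0,\qquad\kappa''(0)=\Lambda(zT)=\frac4h\sum_n\Big(\frac{p_n}{S(p_n)}-1\Big)<0 .\qquad∎$$

By (3.6), the limit $N(0)=N(0+)$ exists, and (3.6) holds at $k=0$ too. The next lemma is the main step.

**Lemma 3.** *Suppose that $h\le\ell$ and $q'(h)=0$. Then:*

*(i) $\kappa'(h)=-\Lambda_h(1)<0$.*

*(ii) Let $g(x)=-\kappa''(x)/x$. If $0<t<x<h$ and $g(x)>0$, then $g(t)\ge g(x)$.*

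*(iii) $N(p)>0$ for all $p>0$.*

*Proof.* Write $s=s_{z_0}=a+i\tau w$, with $a$ and $w$ real. If $\tau=0$, take $w=\partial_zs_z|_{z=z_0}$. The identities below are derived for $\tau>0$, and they extend to $\tau=0$ by continuity in $z_0$. In both cases $w>0$ on $(0,\ell)$. Define

$$A(y)=\int_0^y|s|^2,\qquad C(y)=\int_0^y|s'|^2,\qquad\mathcal L\chi=A\chi''-A'\chi'+C\chi .$$

From $s''=z_0s$ we get $\bar ss'=C+z_0A$. It follows that $\mathcal Ls=0$, hence $\mathcal Lw=0$, and that

$$w'a-wa'=A>0. \tag{3.9}$$

For real $z$ we have $(z-\bar z_0)\int_0^y\bar ss_z=\bar ss_z'-\bar s's_z$. Multiply by $(z-z_0)s(y)$, take imaginary parts and divide by $\tau$. The result is

$$\mathcal Ls_z(y)=\Pi(z)\int_0^y\big[w(y)a(t)-a(y)w(t)\big]s_z(t)\,dt .$$

By (3.9), $a/w$ decreases on $(0,\ell)$, so the bracket is nonnegative for $t<y<\ell$. Applying (3.5) to $\mathcal Ls_z(y)$ and to $z\mathcal Ls_z(y)$ gives

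$$\mathcal L\big[\kappa(h-\cdot)\big]\ge0,\qquad\mathcal L\big[\kappa''(h-\cdot)\big]\ge0\qquad\text{on }(0,h). \tag{3.10}$$

Since $\mathcal Lw=0$, every $C^2$ function $\chi$ satisfies

$$\Big(\frac{w^2}A\Big(\frac\chi w\Big)'\Big)'=\frac{w\,\mathcal L\chi}{A^2}. \tag{3.11}$$

(i) Take $\chi(y)=\kappa(h-y)$ and $b=\chi'(0)=\Lambda_h(1)$. As $y\to0$ we have $w\sim y^3/6$ and $A\sim y^3/3$, so $(\chi'w-\chi w')/A\to-b$. If $b\le0$, then (3.10) and (3.11) show that $\chi/w$ is nondecreasing on $(0,h)$. Since $\chi(h)=\kappa(0)<0$, this forces $\kappa<0$ on $(0,h)$. That contradicts $\int_0^hx\kappa\,dx=0$, so $b>0$.

(ii) For $\gamma\ge0$ take $\chi(y)=\kappa''(h-y)+\gamma(h-y)$. Since $\mathcal L(h-y)=A'+C(h-y)\ge0$, we have $\mathcal L\chi\ge0$. By (3.11), $(\chi/w)'$ can change sign only from negative to positive. Hence $\{\chi<0\}$ is an interval, and it reaches $y=h$ because $\chi(h)=\kappa''(0)<0$. Equivalently, $\{g>\gamma\}$ is an interval with left endpoint $0$. Let $\gamma\uparrow g(x)$.

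(iii) Taking Laplace transforms in $y$ verifies that

$$s_z(y)=a(y)+(z-\xi)w(y)+\Pi(z)\int_0^yw(y-t)s_z(t)\,dt .$$

Thus the affine part of $J$ has slope $j=\int_0^hx\,w(h-x)\,dx>0$. The same formula gives

$$(p+z)J(z)=pJ(z)+s_z(h)-h=b_1(p+z)-b_0+\Pi(z)R(z),$$

where $b_1=pj+w(h)>0$, $b_0$ is real, and $R$ is entire and nonnegative on $[0,\infty)$. Therefore

$$J=b_1-b_0G_p+\Pi RG_p .$$

Comparing the slopes of the affine parts and using (3.3), we find $b_0=j\,\Pi(-p)>0$. Now apply $\Lambda_h$. Since $\Lambda_h(J)=0$, (3.5) and (i) give $b_0N(p)\ge b_1\Lambda_h(1)>0$. ∎

Part (iii) controls the second term of (3.6). The first term will be controlled by (i), (ii) and the following inequality.

**Lemma 4.** *Let $D$ be continuous on $[0,r]$ and subadditive: $D(x+y)\le D(x)+D(y)$. Then*

$$\Delta(r):=\int_0^rx(3r^2-5x^2)D(x)\,dx\ge0 .$$

*Equality implies that $D(x+y)=D(x)+D(y)$ whenever $x,y\ge0$ and $x+y\le r$.*

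*Proof.* By scaling, take $r=1$. Let $\Omega=\sqrt{71}/2$, and define $\rho$ on $(0,1]$ by

$$\rho(e^{-x})=\frac{e^{-x}}{19}\Big[3+e^{-9x/2}\Big(35\cos\Omega x-\frac{65}{\sqrt{71}}\sin\Omega x\Big)\Big].$$

We claim that, for every continuous $D$,

$$\Delta(1)=30\int_0^1\!\!\int_0^1\rho(s)\,t^2(1-t)^2\big[D(ts)+D((1-t)s)-D(s)\big]\,dt\,ds. \tag{3.12}$$

It suffices to check this for $D(x)=x^j$, $j=0,1,2,\dots$. We have

$$\int_0^1\rho(s)s^jds=\frac1{19}\Big[\frac3{j+2}+\frac{35j+195}{j^2+13j+60}\Big]=\frac{2(j+3)(j+5)}{(j+2)(j^2+13j+60)}$$

and

$$30\int_0^1t^2(1-t)^2\big[t^j+(1-t)^j-1\big]dt=\frac{(1-j)(j^2+13j+60)}{(j+3)(j+4)(j+5)} .$$

Their product is $\frac3{j+2}-\frac5{j+4}$, as required.

It remains to show that $\rho>0$. The trigonometric expression in its definition has amplitude less than $36$. It is positive up to its first zero, $x_0=\Omega^{-1}\arctan(7\sqrt{71}/13)>0.32$. For $x=x_0+y$ with $y\ge0$, its product with $e^{-9x/2}$ is at least

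$$-36\,e^{-1.44}\,\Omega\,y\,e^{-9y/2}\ \ge\ -\frac{8\,\Omega\,e^{-1.44}}{e}\ >\ -2.95 .$$

So $\rho>0$, and both assertions follow from (3.12). ∎

**Proof of Theorem 2.** Adding variables on which $u$ does not depend, we may assume $d=3$.

(1) *The inequality.* For a unit vector $\omega$ let

$$D_\omega(r)=\big\langle|u(\cdot+r\omega)-u|\big\rangle=1-\big\langle u(\cdot+r\omega)\,u\big\rangle .$$

This is continuous in $(\omega,r)$ and subadditive in $r$. Its average over $\omega$ is the subadditive function

$$D(r)=1-\sum_k|\hat u_k|^2\frac{\sin|k|r}{|k|r}.$$

Integrate by parts in (3.6) and sum against $|\hat u_k|^2$. Since $\int_0^h\kappa=-q(h)$ by (3.7), we obtain

$$q(h)-Q(u)=\int_0^hx\kappa'(x)D(x)\,dx+\sum_k|\hat u_k|^2(1+\cos|k|h)\,N(|k|^2). \tag{3.13}$$

The sum is nonnegative by Lemma 3(iii). To treat the integral, put

$$P(x)=\frac1{2x^5}\int_0^xt^4g(t)\,dt,\qquad\text{so that}\qquad xP'+5P=\frac g2 .$$

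Two integrations by parts, using $\kappa(h)=\int_0^hx\kappa=0$, give $P(h)=-\kappa'(h)/(2h^2)>0$.

We also have $P'\le0$ on $(0,h)$. If $g(x)>0$, then Lemma 3(ii) gives $P(x)\ge g(x)/10$. If $g(x)\le0$, the same lemma gives $g\le0$ on $[x,h]$, and so $x^5P(x)\ge h^5P(h)>0$. In both cases $xP'=g/2-5P\le0$.

Next,

$$\kappa'(x)=P(h)(3h^2-5x^2)-\int_x^hP'(r)(3r^2-5x^2)\,dr,$$

because the two sides agree at $h$ and both have derivative $-xg(x)$. Since $P'(r)=O(r^{-2})$ near $0$, Fubini's theorem and Lemma 4 give

$$\int_0^hx\kappa'(x)D(x)\,dx=P(h)\Delta(h)-\int_0^hP'(r)\Delta(r)\,dr\ge0 .$$

Thus $Q(u)\le q(h)$ on every torus. Testing this on constants and on square waves of other widths shows that $h$ is optimal.

(2) *The case of equality.* If $Q(u)=q(h)$, then $\Delta(h)=0$. So $D$, and hence every $D_\omega$, is additive on $[0,h]$.

Lift $u$ to $\mathbb R^3$, and let $x'$ lie on a segment $[x,x'']$ of length at most $h$. Additivity says that for almost every $y$, the relation $u(x+y)=u(x''+y)$ implies $u(x'+y)=u(x+y)$. Hence, in any open ball of diameter $h$, the points of density one of $\{u=1\}$ form a convex set, and so do those of $\{u=-1\}$. These two sets are disjoint and fill the ball up to a null set. In the ball, $u$ is therefore constant or the sign of an affine function.

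Moving the ball along an interface shows that the support of $\nabla u$ is a union of whole planes. No two of them meet the same ball, so they are parallel and at least $h$ apart. Thus $u(x)=U(\omega\cdot x)$, where the jumps of $U$ are at least $h$ apart.

The sum in (3.13) vanishes too. By Lemma 3(iii), every nonzero frequency of $U$ is an odd multiple of $\pi/h$. Hence $U(t+h)+U(t)=2\hat u_0$ almost everywhere. The left side takes values in $\{0,\pm2\}$, so either $U$ is constant or $U(t+h)=-U(t)$. In the first case $\infty$ is also optimal. In the second case $U$ is a square wave of width $h$. In particular, no other finite width is optimal. The theorem now follows from (3.1). ∎

**Lemma 5.** *Assume (A), (B) or (C). If some finite width is optimal, then $q$ has a finite critical point $h\le\ell$.*

*Proof.* This is clear if $\ell=\infty$, so let $\tau>0$ and $z_0=\mu^2$. Since $q(0+)=0$ and $q>0$, it is enough to find $h\le\ell$ with $q'(h)\le0$.

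Let $\alpha=\arg\mu$. Since $\xi>0$, we have $0<\alpha<\pi/4$. The function $w$ is a positive multiple of

$$\mu_1\cosh\mu_1y\,\sin\mu_2y-\mu_2\sinh\mu_1y\,\cos\mu_2y,$$

whose derivative is $|\mu|^2\sinh\mu_1y\,\sin\mu_2y$. So $\ell$ is the only zero of $w$ in $(0,2\pi/\mu_2]$, and $\pi/\mu_2<\ell<2\pi/\mu_2$. Put

$$\theta(h)=\arg\tanh\frac{\mu h}2=\arctan\frac{\sin\mu_2h}{\sinh\mu_1h}\in(-\alpha,\alpha).$$

The derivative $\theta'$ has the sign of $-w$, and increasing $h$ by $2\pi/\mu_2$ moves $\theta$ towards $0$. Hence $\theta(\ell)=\min\theta<0$.

*Cases (A) and (C).* Since $\Pi>0$ on the real axis, for $f$ bounded on $[0,\infty)$ we can write

$$\Lambda(f)=2\operatorname{Re}\big(r_0f(z_0)\big)+\int f(z)\frac{z\,\beta(dz)}{\Pi(z)} .$$

By (3.4), $r_0=-1/S'(-z_0)$. With $\vartheta(z)=\arg(z_0-z)\in[2\alpha,\pi)$, Lemma 1 gives

$$S'(-z_0)=\int\big(1-e^{-2i\vartheta(z)}\big)\eta(dz)=2i\int e^{-i\vartheta(z)}\sin\vartheta(z)\,\eta(dz).$$

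So $r_0$ is a positive multiple of $ie^{i\vartheta_*}$, where $\vartheta_*\in[2\alpha,\pi)$ is at most the supremum of $\vartheta$ on the support of $\nu$. Consequently

$$H(h):=\operatorname{Re}\Big(\frac{r_0}{\mu^3}\tanh\frac{\mu h}2\Big)\quad\text{has the sign of}\quad3\alpha-\vartheta_*-\theta(h). \tag{3.14}$$

By (3.9), $s(\ell)=a(\ell)$ is real and negative. Also $J>0$ on $[0,\infty)$. So (3.7) yields

$$-\frac{\ell^2}2q'(\ell)\ge2\Big(1-\frac{\ell}{a(\ell)}\Big)H(\ell),$$

and it suffices to show that $H(\ell)\ge0$.

In case (A), every $z$ in the support of $\nu$ satisfies $3z\le1/2\le|z_0|$. Therefore

$$\operatorname{Im}\big(e^{-3i\alpha}(z_0-z)\big)=z\sin3\alpha-|z_0|\sin\alpha\le0 .$$

This gives $\vartheta_*\le3\alpha$, and so $H(\ell)>0$.

In case (C), $\eta$ is a point mass and $z\beta(dz)=0$. Using $\sum_n8(\pi n)^{-2}G_{p_n}=(1-2T/h)/z$, we find

$$q(h)-q(\infty)=4H(h)/h. \tag{3.15}$$

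By hypothesis, $H(h)\ge0$ for some $h$. Since $\theta(\ell)\le\theta(h)$, (3.14) gives $H(\ell)\ge0$.

*Case (B).* Let $k>0$ be the unique solution of $K(k^2)=2k\sqrt{1+2k^2}$. We show that $h=\pi/k$ has the required properties.

By (3.2),

$$K(p)\ge\frac{\Pi(-p)}{p+m}-p-1=\frac{\tau^2+(\xi-1)^2}{p+m}.$$

For $p=1+2\mu_2^2$ we have $\tau^2=2\mu_2^2(p+m)$, so $K(p)\ge2\mu_2^2$. Then (B) gives $K(\mu_2^2)\ge2\mu_2\sqrt{1+2\mu_2^2}$. Hence $k\ge\mu_2$ and $h<\ell$.

Put $t=\sqrt{2+k^{-2}}>\sqrt2$. Condition (B) means $K'(p)\le-K(p)/(2p)$. Thus

$$S'(p_1)\le1-t,\qquad S(p_1)=k^2(t^2+2t-1).$$

For $n\ge3$ we use $S'\le1$ and $S(p_n)\ge k^2(n^2+t^2-2)$. By (3.8), it remains to prove

$$(t^2+2t-1)^2\sum_{n\ge3}(n^2+t^2-2)^{-2}\le t-1. \tag{3.16}$$

Let $Y=t^2+7>9$. For $n=2i+1\ge5$ we have $n^2+t^2-2\ge Y+4i^2$. So the sum is at most

$$\frac1{Y^2}+\int_1^\infty\frac{dx}{(Y+4x^2)^2}\le\frac\pi{8Y^{3/2}}+\frac8{3Y^3}\le\frac1{2Y^{3/2}}\le\frac2{(t^2+7)(3t+7)} .$$

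The last step uses $3t+7\le4\sqrt Y$. Now (3.16) follows from

$$(t-1)(t^2+7)(3t+7)-2(t^2+2t-1)^2=t^2(t-2)^2+6t^2+36t-51>0 .\qquad∎$$

**Proof of Theorem 1.** If a finite width is optimal, apply Lemma 5 and Theorem 2. Otherwise $q(h)<q(\infty)=1/S(0)$ for all finite $h$. Then $K(0)<\infty$, so (A) or (C) holds.

For $0<t\le1$, define $Q_t$ and $q_t$ using the symbol $S_t(p)=tp+1+K(p)$. After a change of length scale, this symbol satisfies the same hypothesis, (A) or (C). The function $M(t)=\max q_t$ is continuous and nonincreasing, and $M(1)=1/S(0)$. For small $t$ we have $M(t)>1/S(0)$, because $K$ is strictly decreasing.

Let $t_*$ be the least $t$ with $M(t)=1/S(0)$. For $t<t_*$, the case already proved gives $Q_t\le M(t)$. Since $Q_t$ is nonincreasing in $t$, letting $t\uparrow t_*$ extends this inequality to all $t\le1$. In particular $Q\le1/S(0)$.

Suppose that a nonconstant $u$ gives equality. Since $1/S_t-1/S=(1-t)p/(SS_t)$, there is $c>0$ such that

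$$M(t)-1/S(0)\ge Q_t(u)-Q(u)\ge c(1-t).$$

On the other hand, any maximizer $h_t$ of $q_t$ tends to $\infty$ as $t\uparrow1$, because $\infty$ is the only maximizer of $q$. With $p_n=(n\pi/h_t)^2$, it follows that

$$M(t)-1/S(0)\le q_t(h_t)-q(h_t)\le\frac{1-t}t\sum_n\frac{8\,p_n}{\pi^2n^2(1+p_n)^2}=o(1-t).$$

This is a contradiction. So only $u\equiv\pm1$ give equality, and (3.1) completes the proof. ∎

**Proof of Corollary 1.** (i) The lower bound holds on every torus. For the upper bound, use $\phi_{h'}$ with $L/(2h')$ an integer and $h'$ tending to an optimal width.

(ii) Place the perturbation in a large cubic torus with one axis along $\omega$. If $h<\infty$, take its side to be a multiple of $2h$. The change in total energy on this torus is nonnegative. Since $v$ is summable, it converges to the change in (2.1) as the side tends to infinity. ∎

## 4. An example

Take $K(p)=2\lambda/(p+1)$. This is $v(x)=\lambda e^{-|x|}$ on the line, which is the example of [GLL], and $v(x)=\lambda e^{-|x|}/(2\pi|x|)$ in space. Here

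$$z_0=1+i\sqrt{2\lambda},\qquad\tan2\alpha=\sqrt{2\lambda},\qquad\vartheta_*=\pi/2 .$$

By (3.14) and (3.15), stripes have lower energy than the constants exactly when

$$3\alpha-\min_{t>0}\arctan\frac{\sin t}{\sinh(t\cot\alpha)}>\frac\pi2. \tag{4.1}$$

The left side increases with $\lambda$. So there is a single critical coupling $\lambda_c$, which by Theorem 1 is the same for $d=1,2,3$. Below $\lambda_c$ the ground states are $\pm(1+2\lambda)^{-1}$, and above it they are stripes. At $\lambda_c$ the constants coexist with stripes of the finite width $\ell$, so the transition is of first order.

The energy of an isolated kink vanishes at $\lambda=3/2$, and this is the transition point given in the arXiv version of [GLL]. There $\alpha=\pi/6$, so (4.1) already holds and $\lambda_c<3/2$. Numerically, $\lambda_c\approx1.492$ and $\ell\approx5.2$. The difference arises because the kinks have oscillating tails and bind to one another.

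## 5. Discussion and related work

In one dimension, periodicity of minimizers goes back to Müller [M], and [GLL] proved it for all couplings by reflection positivity. In higher dimensions, exact stripes near a critical coupling were obtained on the lattice by Giuliani and Seiringer [GS]. Continuum results followed for anisotropic perimeters [GR, DR1], for their diffuse versions [DKR], and for the isotropic perimeter with a rapidly decaying repulsion [DR2]. Reggiani then solved the isotropic sharp interface problem with Coulomb or Yukawa repulsion, first for $d\le7$ [R1] and then in all dimensions [R2].

Our proof owes its outline to [R1]. That paper contains the identity behind (3.6) for a single Yukawa kernel and its lift to a radial kernel. It also splits the excess energy into a geometric and a spectral part, and it has a rigidity statement like our step (2). These ideas are related to linear programming bounds [CE] and to extremal functions of exponential type [CLV]. Lemma 1 is an instance of the factorization of generalized Nevanlinna functions [DLLS]. The use of a piecewise linear nonlinearity goes back at least to McKean [Mc].

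In [R1], the auxiliary kernel is positive for $d\le3$, and the perimeter controls its contribution. Here there is no perimeter, the kernel $\kappa$ changes sign, and the symbol may have complex poles. The new ingredients are Lemma 3, which establishes the shape of $\kappa$ and the positivity of $N$, and Lemma 4, which takes over the role of the perimeter.

Several questions remain open. We do not know whether Theorem 1 holds for every reflection positive interaction, since Theorem 2 says nothing when the optimal width exceeds $\ell$. The spherical average in (3.13) limits the proof to $d\le3$, and external fields are not treated. Finally, the reduction (3.1) needs a well that is the minimum of two parabolas, so the quartic well will require a further idea.
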